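\documentclass{article}
\usepackage[a4paper, total={6.2in, 8.2in}]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\newcommand{\Mod}{\mathbf{Mod}}
\newcommand{\CAlg}{\mathbf{CAlg}}
\newcommand{\Lin}{\mathbf{Lin}}
\newcommand{\Dual}{\mathbf{Dual}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\one}{\mathbf{1}}

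\begin{document}
\title{Pure maps are effective descent morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that $i)$ a map in a locally $\lambda$-presentable category or $\infty$-category is $\lambda$-pure iff it is an effective descent morphism for every $\lambda$-ary system of coefficient categories, $ii)$ a map of commutative ring spectra satisfies descent for modules iff it becomes descendable over an ultrapower of its domain, and $iii)$ these maps also satisfy descent for dualizable linear $\infty$-categories. In particular, dualizable categories satisfy faithfully flat descent.
\end{abstract}

\subsubsection*{Introduction}
In a locally $\lambda$-presentable category every $\lambda$-pure map is a regular monomorphism \cite{AR}. This extends to $\lambda$-accessible categories with pushouts \cite{AHT} or with products \cite{HP}. Kanalas \cite{Kan} obtained strict monomorphisms in categories of models of coherent theories and, for sufficiently pure maps and given enough strongly compact cardinals, in all accessible categories. These results say that \emph{morphisms} descend along pure maps. For commutative rings \emph{objects} descend too, and this characterizes purity: by the theorem of Olivier and Joyal--Tierney, modules descend along $R\to S$ iff it is a pure map of $R$-modules (\cite{Oli}, \cite{JT}; see \cite{Mes00} for a proof). For locally presentable categories, Mesablishvili \cite{Mes12} gave a criterion for a pure map to be effective in this sense.

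In higher algebra some sufficient conditions are known. Modules and linear $\infty$-categories descend along the descendable maps of Mathew \cite{Mat}. Mann showed that modules also descend along filtered colimits of descendable maps of bounded index \cite[Section 2.6]{Man}. Faithfully flat maps need not be descendable (\cite{Aok}, \cite{Zel}), and as a result arbitrary linear $\infty$-categories do not satisfy flat descent.

We prove that pure maps are always effective, with no additivity, truncation or base change hypothesis, and that this property characterizes them (Theorem~\ref{main}). From this we get the derived form of the Olivier--Joyal--Tierney theorem, a complete description of the descent maps of commutative ring spectra (Theorem~\ref{classification}). It shows in particular that Mann's condition is necessary. We also get that flat descent for linear $\infty$-categories becomes true once we restrict to the dualizable ones (Theorem~\ref{dualdescent}). Pushouts are assumed throughout and no large cardinals are used; we do not discuss the question about large cardinals asked in \cite{Kan}.

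Here is the idea. A pure map is a filtered colimit of split monomorphisms, and those are effective for formal reasons. There are two obstacles to passing to the colimit: totalizations do not commute with filtered colimits, and a descent datum need not be defined at any stage. But the retractions, although incompatible, assemble to a map into a reduced power. This makes every descent datum a pure subobject of a split one. An argument with Postnikov towers then shows that the totalization of such an object is preserved by all functors which preserve filtered colimits.

From now on ``category'' means $\infty$-category, with \cite{HTT} and \cite{HA} as references. Ordinary categories are a special case. The cardinal $\lambda$ is infinite and regular, and we omit it from the terminology when $\lambda=\omega$. A category is \emph{locally $\lambda$-presentable} if it is cocomplete and generated by a set of $\lambda$-compact objects; for $\lambda=\omega$ we say \emph{compactly generated}. This property passes to coslices and to diagram categories. A functor is \emph{$\lambda$-ary} if it preserves $\lambda$-filtered colimits; for $\lambda=\omega$ we say \emph{finitary}.

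\begin{definition}
Let $\K$ have $\lambda$-filtered colimits. A map $f:A\to B$ is $\lambda$-pure if it is a $\lambda$-filtered colimit in $\K_{A/}$ of split monomorphisms $A\to B_i$.
\end{definition}

So $\lambda$-pure maps are preserved by $\lambda$-ary functors, and by pushouts when those exist. If $\K$ is locally $\lambda$-presentable and $\Phi$ is a $\lambda$-complete proper filter on a set, we have the reduced power and its diagonal
\[
\delta:A\longrightarrow A^{\Phi}=\colim_{T\in\Phi}\prod_T A .
\]
In diagram categories it is computed pointwise. The next statement is classical for ordinary categories (cf.~\cite[Proposition 2.30]{AR}). Its second condition is the usual definition of purity.

\begin{proposition}\label{pure}
For $f:A\to B$ in a locally $\lambda$-presentable category $\K$ the following are equivalent:
\begin{enumerate}
\item[$i)$] $f$ is $\lambda$-pure;
\item[$ii)$] for every commutative square from a map $a\to b$ between $\lambda$-compact objects to $f$, the map $a\to A$ extends to $b$;
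\item[$iii)$] $\delta:A\to A^\Phi$ factors through $f$ for some $\lambda$-complete proper filter $\Phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
$ii)\Rightarrow i)$. Write $f$ as a $\lambda$-filtered colimit of maps $a_i\to b_i$ between $\lambda$-compact objects. Then $B=\colim_i A\sqcup_{a_i}b_i$, and $ii)$ gives a retraction at each stage.

$i)\Rightarrow iii)$. We can index the $B_i$ by a $\lambda$-directed poset $P$. Let $\Phi$ be generated by the sets $\{j: j\geq i\}$, and choose retractions $r_j:B_j\to A$, with no compatibility. In $\K_{A/}$ we get
\[
B=\colim_i B_i\longrightarrow\colim_i\prod_{j\geq i}B_j\xrightarrow{\ (r_j)\ }\colim_i\prod_{j\geq i}A=A^\Phi .
\]
The first map comes from the unit of right Kan extension from the underlying set of $P$.

$iii)\Rightarrow ii)$. The arrow $a\to b$ is $\lambda$-compact in $\K^{\to}$. So its map to $\delta$ factors through some $A\to\prod_TA$. Now project to one coordinate.
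\end{proof}

By $ii)$, pure maps in a compactly generated category are closed under composition and filtered colimits.

\begin{proposition}\label{iso}
Let $\K$ be locally $\lambda$-presentable and let $u\to v$ be $\lambda$-pure in $\K^{\to}$. If $v$ is an equivalence then so is $u$.
\end{proposition}

\begin{proof}
Let $k:a\to b$ be a map between $\lambda$-compact objects. Every map $k\to v$ extends along $k\to 1_b$. By Proposition~\ref{pure}, so does every map $k\to u$. Taking $k:\partial\Delta^n\otimes c\to c$ for all $n$, we see that $\Map(c,u)$ is an equivalence for every $\lambda$-compact $c$.
\end{proof}

Let $\D$ be the category of the ordinals $[n]$, $n\geq 0$, with injective monotone maps, and let $\D_+$ also contain $[-1]=\emptyset$. Below, a \emph{diagram} is a functor on $\D$, a \emph{cone} is a functor on $\D_+$, and $\Tot$ is the limit over $\D$. We restrict cosimplicial objects to $\D$ without comment, as this does not change their limit \cite[Lemma 6.5.3.7]{HTT}.

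\begin{definition}
A diagram or cone is split if it is the restriction of a split augmented cosimplicial object \cite[Definition 4.7.2.2]{HA}. It is $\lambda$-purely split if it has a $\lambda$-pure map, in the category of diagrams or of cones, to a split one.
\end{definition}

Split cones are limit cones \cite[Lemma 6.1.3.16]{HTT}, and every functor preserves them. Every $\lambda$-ary functor preserves $\lambda$-purely split diagrams and cones.

The \emph{\v{C}ech cone} of $f:A\to B$ is $A\to B\rightrightarrows B\sqcup_AB\cdots$. A functor \emph{satisfies descent along $f$} if it sends this cone to a limit cone. For a cone $B$, let $L^nB$ be the colimit of $B$ over the proper subsets of $[n]$. A \emph{pure hypercover} is an augmented cosimplicial object such that $L^nB\to B^n$ is pure for every $n\geq 0$.

\begin{proposition}\label{cech}
In a locally $\lambda$-presentable category the \v{C}ech cone of a $\lambda$-pure map is $\lambda$-purely split. In a compactly generated category every pure hypercover is purely split.
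\end{proposition}

\begin{proof}
For any augmented cosimplicial object $B$, the shift $Y=B^{\bullet+1}$ is split, and omitting the first vertex gives a map of cones $B\to Y$. For the \v{C}ech cone of $f$ this map is a pushout of $f$, viewed as a map of constant cones. So it is $\lambda$-pure.

Let $B$ be a pure hypercover, and let $F_n$ be left adjoint to evaluation of cones at $[n]$. Define cones over $Y$ by
\[
Z_{-2}=B,\qquad Z_n=Z_{n-1}\sqcup_{F_n(Z_{n-1}^n)}F_n(Y^n).
\]
In $\D_+$ every non-identity map raises degree. So $Z_n\to Y$ is an equivalence in degrees $\leq n$, and $Y=\colim Z_n$. For $m<n$ and any $W$ we have $L^nF_mW\simeq(F_mW)^n$. Hence $Z_{n-1}^n=B^n\sqcup_{L^nB}L^nY$. Sorting the proper subsets of $[n+1]$ by whether they contain the first vertex identifies $Z^n_{n-1}\to Y^n$ with $L^{n+1}B\to B^{n+1}$. Thus each $Z_{n-1}\to Z_n$ is pure, and so is their composite $B\to Y$.
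\end{proof}

We now study totalizations of purely split diagrams. The use of truncations below is familiar from the proof that discrete condensed spaces are hypersheaves.

\begin{proposition}\label{power}
Let $X$ be a $\lambda$-purely split diagram in a locally $\lambda$-presentable category, and let $\Phi$ be a $\lambda$-complete proper filter. Then $(\Tot X)^\Phi\to\Tot(X^\Phi)$ is an equivalence.
\end{proposition}

\begin{proof}
For uncountable $\lambda$, countable limits commute with products and with $\lambda$-filtered colimits. So let $\lambda=\omega$. Applying $\Map(c,-)$ for compact $c$, we can assume that $X$ is a diagram of spaces. Fix a pure map $X\to Y$ with $Y$ split.

Write $\tau_k$ for $k$-truncation and put $T_kZ=\Tot\tau_kZ$. The functor $\tau_k$ preserves products and filtered colimits. So does $T_k$, since on $k$-truncated spaces $\Tot$ is a finite limit. Hence the natural map
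\[
c_k(Z):\tau_kT_{k+1}Z\longrightarrow T_kZ
\]
is a finitary functor of $Z$, and it commutes with reduced powers. As $Y$ is split, $c_k(Y)$ is an equivalence. By Proposition~\ref{iso} so is $c_k(X)$, and therefore so is $c_k(X^\Phi)=c_k(X)^\Phi$.

Thus for $Z=X$ and for $Z=X^\Phi$, the tower $(T_kZ)_k$ is a Postnikov tower. Its limit is $\Tot Z$, so $\tau_k\Tot Z\simeq T_kZ$. Consequently the $k$-truncation of our map is the equivalence $(T_kX)^\Phi\to T_k(X^\Phi)$, for every $k$.
\end{proof}

\begin{theorem}\label{absolute}
In a locally $\lambda$-presentable category:
\begin{enumerate}
\item[$i)$] if $X\to Y$ is a $\lambda$-pure map of diagrams and $Y$ is split, then the induced map of limit cones $X^+\to Y^+$ is $\lambda$-pure;
\item[$ii)$] every $\lambda$-purely split cone is a limit cone.
\end{enumerate}
Hence $\lambda$-ary functors between such categories preserve totalizations of $\lambda$-purely split diagrams.
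\end{theorem}

\begin{proof}
$i)$ Factor some $\delta$ as $X\to Y\to X^\Phi$ and pass to limit cones. By Proposition~\ref{power} we have $(X^\Phi)^+\simeq(X^+)^\Phi$, so we get a factorization of $\delta:X^+\to(X^+)^\Phi$ through $Y^+$.

$ii)$ Let $X\to Y\to X^\Phi$ be such a factorization of cones, with $Y$ split. For a cone $Z$ write $c(Z)$ for the arrow $Z^{-1}\to\Tot Z$. By Proposition~\ref{power} we have $c(X^\Phi)\simeq c(X)^\Phi$, so $c(X)\to c(Y)$ is $\lambda$-pure. As $c(Y)$ is an equivalence, Proposition~\ref{iso} applies.
\end{proof}

This takes care of coefficients in a fixed category. Next we let the category vary. Write $\mathbf{Pr}^L$ for the category of presentable categories and left adjoint functors.

\begin{definition}
A $\lambda$-ary system of coefficients on $\K$ is a $\lambda$-ary functor $\F:\K\to\mathbf{Pr}^L$ such that each $\F(X)$ is locally $\lambda$-presentable and, for each map $g$, the right adjoint $g^*$ of $g_!=\F(g)$ is $\lambda$-ary.
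\end{definition}

That $\F$ is $\lambda$-ary means that $\F(\colim X_i)\simeq\lim\F(X_i)$, along the right adjoints, for $\lambda$-filtered colimits. No Beck--Chevalley condition is imposed. Descent for $\F$ is effective descent in the usual sense: $\Tot\F(B^\bullet)$ is the category of all descent data.

\begin{proposition}\label{total}
Let $\F$ be a $\lambda$-ary system of coefficients on a locally $\lambda$-presentable category $\K$, and let $p:\E\to\K$ be the corresponding cocartesian fibration. Then $\E$ is locally $\lambda$-presentable.
\end{proposition}

\begin{proof}
The objects of $\E$ are pairs $(X,x)$ with $x\in\F(X)$. The category $\E$ is locally small and cocomplete: the colimit of the $(X_i,x_i)$ is $(X,x)$, where $g_i:X_i\to X$ is the colimit in $\K$ and $x=\colim g_{i!}x_i$. So it suffices to see that the pairs $(a,c)$ with $a$ and $c$ both $\lambda$-compact are $\lambda$-compact and jointly detect equivalences.

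Suppose that the colimit above is $\lambda$-directed, with transition maps $g_{ij}$. Then $\F(X)$ is the category of cartesian sections of $p$ over $(X_i)$, and $x$ is the reflection of the section $(x_i)$ into it. This reflection is given by
\[
g_i^*x\simeq\colim_{j\geq i}g_{ij}^*x_j .
\]
Indeed, the right side is a cartesian section because the $g_{ij}^*$ are $\lambda$-ary. The construction fixes cartesian sections, and by cofinality it inverts its own unit. So \cite[Proposition 5.2.7.4]{HTT} applies.

The fibre of $\Map((a,c),(X,x))\to\Map(a,X)$ over $u$ is $\Map(c,u^*x)$. Each $u$ has the form $g_iu_i$, and then this fibre is $\colim_{j\geq i}\Map(c,u_i^*g_{ij}^*x_j)$. Hence $(a,c)$ is $\lambda$-compact.

Finally, let $(X,x)\to(Y,y)$ be inverted by all $\Map((a,c),-)$. Taking $c$ initial gives $X\simeq Y$. Then $u^*x\simeq u^*y$ for all $u:a\to X$ with $a$ $\lambda$-compact. These functors $u^*$ are jointly conservative, as $\F(X)$ is the limit of the $\F(a)$.
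\end{proof}

\begin{theorem}\label{cones}
A $\lambda$-ary system of coefficients on a locally $\lambda$-presentable category sends $\lambda$-purely split cones to limit cones.
\end{theorem}

\begin{proof}
Let $B\to Y$ be a $\lambda$-pure map of cones with $Y$ split. The functor $p:\E\to\K$ preserves limits and colimits, and it has the left adjoint $s(X)=(X,\emptyset)$. An arrow $E\to E'$ is cocartesian iff $E\sqcup_{spE}spE'\to E'$ is an equivalence. By \cite[Corollary 3.3.3.2]{HTT}, $\F(B^{-1})$ is the category of lifts of $B$ to $\E$ in which all arrows are cocartesian, and $\Tot\F(B)$ is the category of such lifts of $B|_{\D}$. We compare them by restriction.

Let $E$ be a cocartesian lift, over $\D$ or over $\D_+$, and put $E_Y=E\sqcup_{sB}sY$. The map $E\to E_Y$ is $\lambda$-pure, being a pushout of $sB\to sY$, and $E_Y$ is a cocartesian lift of $Y$. Since $\F(Y)$ is a limit cone, $E_Y$ is the cocartesian transport of an object of $\F(Y^{-1})$. The object $[-1]$ is initial in the category indexing split augmented cosimplicial objects, so this transport extends over the whole splitting of $Y$. Thus $E_Y$ is split, and its limit cone $E_Y^+$ is cocartesian.

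Suppose $E$ is defined on $\D_+$. By Proposition~\ref{total} and Theorem~\ref{absolute} it is a limit cone in $\E$. Also $B$ is a limit cone in $\K$. It follows that restriction is fully faithful.

Suppose $E$ is defined on $\D$. Its limit cone $E^+$ lies over $B$, and $E^+\to E_Y^+$ is $\lambda$-pure by Theorem~\ref{absolute}. The functor from cones to $\E^\to$ given by
\[
Z\longmapsto\big(Z^{-1}\sqcup_{spZ^{-1}}spZ^0\to Z^0\big)
\]
is $\lambda$-ary, and it sends $E_Y^+$ to an equivalence. By Proposition~\ref{iso} it sends $E^+$ to an equivalence. So the augmentation of $E^+$ is cocartesian, and then so are all its arrows. Hence restriction is essentially surjective.
\end{proof}

\begin{theorem}\label{main}
For a map $f:A\to B$ in a locally $\lambda$-presentable category $\K$ the following are equivalent:
\begin{enumerate}
\item[$i)$] $f$ is $\lambda$-pure;
\item[$ii)$] every $\lambda$-ary functor from $\K$ to a locally $\lambda$-presentable category satisfies descent along $f$;
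\item[$iii)$] every $\lambda$-ary system of coefficients on $\K$ satisfies descent along $f$.
\end{enumerate}
If $\lambda=\omega$, all these functors also send pure hypercovers to limit cones.
\end{theorem}

\begin{proof}
That $i)$ implies $ii)$ and $iii)$, and the last sentence, follow from Proposition~\ref{cech} and Theorems~\ref{absolute} and~\ref{cones}.

Either of $ii)$ and $iii)$ implies that each $\lambda$-ary functor $G:\K\to\mathbf{Set}$ satisfies descent along $f$. For $iii)$, take $\F(X)$ to be the power set of $G(X)$, with direct images, and look at singletons. Now let $a\to b$ be a map between $\lambda$-compact objects. Put $H=\pi_0\Map(a,-)$, and let $G\subseteq H$ be the image of $\pi_0\Map(b,-)$. Both functors are $\lambda$-ary. Suppose that $u\in H(A)$ and $fu\in G(B)$. The two images of $fu$ in $G(B\sqcup_AB)$ agree, so $fu=fv$ for some $v\in G(A)$. As $H(f)$ is injective, $u=v$. This is condition $ii)$ of Proposition~\ref{pure}.
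\end{proof}

The coslices of $\K$ form a $\lambda$-ary system of coefficients, so we obtain:

\begin{corollary}
In a locally $\lambda$-presentable category every $\lambda$-pure map $A\to B$ is an effective codescent morphism: $\K_{A/}$ is equivalent to the category of descent data over $B$.
\end{corollary}

This applies to every variety of algebras. For Boolean algebras, where all monomorphisms are pure, it is Makkai's theorem that surjections of Stone spaces are effective descent morphisms.

\begin{remark}
The implications $i)\Rightarrow ii)$ and $i)\Rightarrow iii)$ hold in the generality of \cite{AHT}, i.e.~in a $\lambda$-accessible category $\mathcal{A}$ with pushouts. The proofs of $ii)\Rightarrow i)$ in Proposition~\ref{pure} and of the first half of Proposition~\ref{cech} still work there. Now embed $\mathcal{A}$ into presheaves on its $\lambda$-compact objects. This embedding is $\lambda$-ary, so it preserves $\lambda$-purely split cones. The functors in question extend to presheaves by colimits (for $iii)$ see \cite[Lemma 5.3.2.9]{HA}), and Theorems~\ref{absolute} and~\ref{cones} apply.
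\end{remark}

\begin{remark}\label{modules}
Let $\mathcal{V}$ be presentably symmetric monoidal and compactly generated. The forgetful functors from $\CAlg(\mathcal{V})$ and from $\Mod_S(\mathcal{V})$ are conservative finitary right adjoints, so these categories are compactly generated. By \cite[Corollary 4.8.5.13]{HA}, $S\mapsto\Mod_S(\mathcal{V})$ is a finitary system of coefficients.

We can take for $\mathcal{V}$ the small idempotent complete stable categories \cite{BGT}, and precompose with $R\mapsto\mathrm{Perf}(R)$. So small idempotent complete stable $R$-linear categories descend along pure maps of commutative rings, and along pure maps of commutative ring spectra. By Theorem~\ref{main} algebraic $K$-theory does too. Examples of pure maps of rings are any nonzero algebra over an algebraically closed field, and the completion of an excellent henselian local ring \cite{Pop}.
\end{remark}

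We turn to the description of all descent maps in higher algebra. Here $\C$ is stable, presentably symmetric monoidal and compactly generated, and its compact objects are exactly the dualizable ones. The main example is the category of modules over a commutative ring spectrum. For $R\in\CAlg(\C)$ the category $\Mod_R=\Mod_R(\C)$ has the same properties. We write $\Lin(R)$ for the category of $\Mod_R$-modules in $\mathbf{Pr}^L$, and $S^{[n]}$ for $S^{\otimes(n+1)}$.

\begin{definition}
Let $S\in\CAlg(\C)$ and let $\iota:I\to\one$ be the fibre of its unit. We say that $S$ has index $\leq n$ if $\iota^{\otimes n}:I^{\otimes n}\to\one$ is zero, and that $S$ is descendable if this holds for some $n$. A map $R\to S$ is descendable if $S$ is descendable in $\Mod_R$. A map in $\C$ is phantom if its composite with every map from a compact object is zero.
\end{definition}

Descendable maps are stable under pushout. The tensor product of a phantom with any object is a phantom, since that object is a filtered colimit of dualizable ones. We use the following known results.

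\begin{theorem}\label{known}
$i)$ The fibre of $X\to\Tot(X\otimes S^{[\bullet]})$ is $\lim_nI^{\otimes n}\otimes X$. $ii)$ $S$ is descendable iff $\one$ lies in the thick tensor ideal generated by $S$. $iii)$ The functors $\Mod$ and $\Lin$ satisfy descent along descendable maps.
\end{theorem}

\begin{proof}
For $i)$ see \cite[Proposition 2.14]{MNN}, and for the rest see \cite[Section 3]{Mat}.
\end{proof}

\begin{proposition}\label{local}
Let $\F$ be a functor from $\CAlg(\C)$ to categories which satisfies descent along pure maps and along descendable maps. If $\one\to R$ is pure and $R\to R\otimes S$ is descendable, then $\F$ satisfies descent along $\one\to S$.
\end{proposition}

\begin{proof}
Both kinds of maps are stable under pushout. So
\[
\F(\one)\simeq\Tot_m\F(R^{[m]})\simeq\Tot_m\Tot_n\F(R^{[m]}\otimes S^{[n]})\simeq\Tot_n\F(S^{[n]}).\qedhere
\]
\end{proof}

\begin{theorem}\label{classification}
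For $S\in\CAlg(\C)$ the following are equivalent:
\begin{enumerate}
\item[$i)$] $\one\to S$ is a universal effective monomorphism: $R\simeq\Tot(R\otimes S^{[\bullet]})$ for all $R\in\CAlg(\C)$;
\item[$ii)$] modules descend: $\C\simeq\Tot\Mod_{S^{[\bullet]}}$;
\item[$iii)$] $\iota^{\otimes n}$ is phantom for some $n$;
\item[$iv)$] for some $n$, $S$ is a filtered colimit of commutative algebras of index $\leq n$;
\item[$v)$] $R\to R\otimes S$ is descendable for some ultrapower $R=\one^\Phi$.
\end{enumerate}
If $S$ is $\aleph_1$-compact in $\C$, these hold iff $S$ is descendable.
\end{theorem}

\begin{proof}
$ii)\Rightarrow i)$. The unit of the equivalence is the map $X\to\Tot(X\otimes S^{[\bullet]})$.

$i)\Rightarrow iii)$. Each $X\in\C$ is a retract of the free commutative algebra on $X$. So $\lim_nI^{\otimes n}\otimes X=0$ by Theorem~\ref{known}. Put $G_n(X)=\pi_0\Map(\one,I^{\otimes n}\otimes X)$, with transition maps $t:G_{n+1}\to G_n$. As the limit vanishes, $1-t$ is bijective on $\prod_nG_n(X)$. As $\one$ is compact, each $G_n$ preserves direct sums.

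Suppose that $iii)$ fails. For each $n$ choose a compact $K_n$ and a map $K_n\to I^{\otimes n}$ whose composite with $\iota^{\otimes n}$ is nonzero. It corresponds to an element $g_n\in G_n(K_n^\vee)$ with $t^ng_n\neq0$. Let $X=\bigoplus_nK_n^\vee$, and solve $(1-t)a=(g_n)_n$ in $\prod_nG_n(X)$. Project this equation to the summand $K_k^\vee$. Its right side becomes $g_k$, placed in position $k$, and its only solution is
\[
(t^kg_k,\dots,tg_k,g_k,0,0,\dots).
\]
So all components of $a_0\in\bigoplus_kG_0(K_k^\vee)$ are nonzero, a contradiction.

$iii)\Rightarrow v)$. Write $I^{\otimes n}$ as a filtered colimit of compact objects $K_i$. The maps $K_i\to\one$ are zero, so the maps from $\one$ to their cofibres split. Hence the map from $\one$ to the cofibre of $\iota^{\otimes n}$ is pure in $\C$. By Proposition~\ref{pure}, $\delta\circ\iota^{\otimes n}=0$ for some $\delta:\one\to\one^\Phi$, and we can enlarge $\Phi$ to an ultrafilter. Now $\delta$ is the unit of the commutative algebra $R=\one^\Phi$. The map $R\otimes\iota^{\otimes n}$ is the $R$-linear extension of $\delta\circ\iota^{\otimes n}$, so it is zero.

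$v)\Rightarrow ii)$. The map $\one\to\one^\Phi$ is pure in $\CAlg(\C)$. The functor $\Mod$ satisfies descent along pure maps by Theorem~\ref{main} and Remark~\ref{modules}. Apply Theorem~\ref{known} and Proposition~\ref{local}.

Next suppose that $iii)$ holds and $S$ is $\aleph_1$-compact. Then $\iota^{\otimes2n}$ is a composite of two phantoms, and its domain is a retract of the colimit $Z$ of a sequence of compact objects $K_j$. A phantom out of $Z$ factors through $\bigoplus_j\Sigma K_j$, so its composite with a second phantom is zero. Thus $S$ has index $\leq2n$. This proves the last sentence.

$iii)\Rightarrow iv)$. Write $S$ as a filtered colimit of compact objects $S_i$ of $\CAlg(\C)$. Each $S_i$ satisfies $iii)$ with the same $n$, because its fibre maps to $I$ over $\one$. Each $S_i$ is also $\aleph_1$-compact in $\C$: this holds for free algebras on compact objects, and it is preserved by relative tensor products and retracts. So each $S_i$ has index $\leq2n$.

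$iv)\Rightarrow iii)$. Forming $I^{\otimes n}$ commutes with filtered colimits, so a map into it from a compact object factors through a stage.
\end{proof}

\begin{remark}
The implication $iv)\Rightarrow ii)$ is due to Mann \cite{Man}, who works with analytic rings. The doubling of the index is as in \cite[Section 11.2]{BS}. The direct sum argument is a variant of Emmanouil's criterion for the Mittag-Leffler condition \cite{Emm}. For countable ring spectra, Bousfield \cite[Section 6]{Bou} related nilpotence to uniform convergence of the Adams spectral sequence.
\end{remark}

Condition $i)$ describes the covering maps of the canonical topology. The connective case reduces to it:

\begin{corollary}
A map $R\to S$ is a universal effective monomorphism of connective commutative ring spectra iff the $\pi_0R$-algebra $\pi_0R\otimes_RS$ satisfies the conditions of Theorem~\ref{classification}.
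\end{corollary}

\begin{proof}
Call an $R$-module $M$ complete if $M\simeq\Tot(M\otimes_RS^{[\bullet]})$. If the conditions hold, every $\pi_0R$-module is complete. So for connective $M$ each $\tau_{\leq k}M$ is complete. Then $M$ is complete, because $M\otimes_RS^{[n]}\simeq\lim_k(\tau_{\leq k}M)\otimes_RS^{[n]}$. This applies to all connective $R$-algebras.

Conversely, after a pushout we can assume that $R$ is discrete. Using free algebras, we see that $M\to\Tot(M\otimes_RS^{[\bullet]})$ is an isomorphism on $\pi_{\geq0}$ for connective $M$. Applying this to the suspensions of $M$ shows that $M$ is complete. A nonzero map from a bounded complex $K$ of finitely generated projective modules to $R$ stays nonzero on the subcomplex of $K$ in homological degrees $\leq0$. The dual of this subcomplex is connective. So in the proof of $i)\Rightarrow iii)$ above we can choose all $K_n^\vee$ connective, and that proof applies.
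\end{proof}

Finally we go one categorical level up. Let $\Dual(R)\subseteq\Lin(R)$ be the full subcategory of dualizable objects. Call a category $\M$ \emph{assembled} if it has filtered colimits and there are a compactly generated category $\mathcal{N}$ and finitary functors $h:\M\to\mathcal{N}$, $k:\mathcal{N}\to\M$ such that $kh\simeq1$ and $k$ preserves limits. This property passes to $\Fun(J,\M)$ for small $J$.

\begin{theorem}\label{ab6}
An object $\M\in\Lin(R)$ is dualizable iff it satisfies the axiom (AB6): for every family of filtered diagrams $W_a:J_a\to\M$, indexed by a set $A$, the map
\[
\colim_{j\in\prod_aJ_a}\ \prod_aW_a(j_a)\longrightarrow\prod_a\colim_{J_a}W_a
\]
is an equivalence. In this case $\M$ is assembled.
\end{theorem}

\begin{proof}
Dualizability over $\Mod_R$ is equivalent to dualizability over spectra \cite[Chapter 1, Section 9.4]{GR}. For the rest see \cite[Section 1]{Efi}; one takes for $k$ the colimit functor on ind-objects of $\aleph_1$-compact objects, and for $h$ its left adjoint.
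\end{proof}

\begin{proposition}\label{assembled}
A finitary functor $G:\M\to\M'$ between assembled categories preserves totalizations of purely split diagrams.
\end{proposition}

\begin{proof}
Let $X$ be purely split. The limit cone $Z$ of $hX$ is purely split by Theorem~\ref{absolute}, and $kZ$ is the limit cone of $X$. The cone $h'GkZ$ is purely split, hence a limit cone. Applying $k'$ shows that $GkZ$ is a limit cone.
\end{proof}

\begin{theorem}\label{dualdescent}
The conditions of Theorem~\ref{classification} hold iff dualizable categories descend along $\one\to S$, i.e.~iff $\Dual(\one)\simeq\Tot\Dual(S^{[\bullet]})$.
\end{theorem}

\begin{proof}
If dualizable categories descend, then comparing maps from $\Fun((\Delta^n)^{op},\C)$ to $\C$ on both sides, for all $n$, gives $\C\simeq\Tot\Mod_{S^{[\bullet]}}$.

For the converse, note that $\Dual$ satisfies descent along descendable maps. This follows from Theorem~\ref{known}, since dualizability in a limit of symmetric monoidal categories is checked termwise \cite[Proposition 4.6.1.11]{HA}. By Proposition~\ref{local} it remains to treat a pure map $R\to S$. Replacing $\C$ by $\Mod_R$, we can assume $R=\one$.

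Tensoring with a dualizable object of $\Lin(\one)$ preserves limits. So $\M\simeq\Tot(\M\otimes_\C\Mod_{S^{[\bullet]}})$ for dualizable $\M$, and the comparison functor is fully faithful.

Let $\M^\bullet$ be a descent datum of dualizable categories, and put $\M=\Tot\M^\bullet$. The $\C$-module $\Mod_S$ is dualizable \cite[Remark 4.8.4.8]{HA}. Hence
\[
\M\otimes_\C\Mod_S\simeq\Tot(\M^\bullet\otimes_\C\Mod_S)\simeq\Tot\M^{\bullet+1}\simeq\M^0 .
\]
So $\M^n$ is the category of $S^{[n]}$-modules in $\M$. It follows that the projection $L:\M\to\M^0$ is conservative, that $W\simeq\Tot(W\otimes S^{[\bullet]})$ for all $W\in\M$, and that the forgetful functors $\M^n\to\M$ preserve limits and colimits. We have to show that $\M$ is dualizable, and we do so by checking (AB6).

\emph{Claim.} If $J$ is small and $X$ is a purely split diagram in $\Fun(J,\M)$, then $\colim_J\Tot X\simeq\Tot\colim_JX$.

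First let $Z$ be a purely split diagram in $\M$. Its image in each $\M^n$ is purely split. By Proposition~\ref{assembled}, the totalizations of these images are preserved by the transition functors of $\M^\bullet$. So they define an object of $\M$, which is $\Tot Z$. In particular $L\Tot Z\simeq\Tot LZ$. This applies to each $X(j)$ and to $\colim_JX$. As $L$ is conservative and preserves colimits, the claim reduces to the same statement for $LX$. That is Proposition~\ref{assembled} for the functor $\colim_J:\Fun(J,\M^0)\to\M^0$.

Now take filtered diagrams $W_a:J_a\to\M$ for $a\in A$. Put $J=\prod_aJ_a$, and define a diagram in $\Fun(J,\M)$ by
\[
X^n(j)=\prod_a\big(W_a(j_a)\otimes S^{[n]}\big).
\]
We show that $X$ is purely split. Write $S=\colim_{i\in P}S_i$, with $P$ directed and each $\one\to S_i$ split. For $i\in P^A$ put
\[
X_i^n(j)=\prod_a\big(W_a(j_a)\otimes S^{[n]}\otimes S_{i_a}\big).
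\]
Each $X\to X_i$ is a split monomorphism of diagrams. For $n\geq0$ these products can be formed in $\M^n$, where (AB6) holds. Hence
\[
\colim_{i\in P^A}X_i^n(j)\simeq\prod_a\big(W_a(j_a)\otimes S^{[n]}\otimes S\big).
\]
The right side is a split diagram, since $S^{[\bullet]}\otimes S$ is split. So $X$ is purely split. By the claim, and by (AB6) in each $\M^n$ once more,
\[
\colim_J\prod_aW_a(j_a)\simeq\colim_J\Tot X\simeq\Tot\colim_JX\simeq\Tot\prod_a\Big(\colim_{J_a}W_a\otimes S^{[\bullet]}\Big)\simeq\prod_a\colim_{J_a}W_a .
\]
The composite is the map in (AB6).
\end{proof}

If $R\to S$ is faithfully flat then $\pi_*X\to\pi_*(X\otimes_RS)$ is injective for every $R$-module $X$, so $\iota$ is phantom. This gives:

\begin{corollary}
Dualizable linear categories satisfy descent along all faithfully flat maps of commutative rings and of commutative ring spectra. In particular so do the invertible ones.
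\end{corollary}

\begin{remark}
Faithfully flat maps which are not descendable exist by \cite{Aok} and \cite{Zel}. So the ultrapower in Theorem~\ref{classification} cannot be omitted.

Dualizability in Theorem~\ref{dualdescent} cannot be omitted either, by an argument of Clausen and Scholze \cite{CS}. Consider the simplicial object $\Mod_{S^{[\bullet]}}$ of $\Lin(\one)$, with the forgetful functors, augmented to $\C$. It splits after base change to $S$. If $\Lin$ satisfies descent along $\one\to S$, it is therefore a colimit diagram. Passing to right adjoints, $\one$ is the geometric realization of the $S$-modules $\mathrm{Hom}(S^{[\bullet]},\one)$. Being compact, $\one$ is a retract of a finite stage, so $S$ is descendable.
\end{remark}

Having a compact generator is local for the fppf topology by a theorem of To\"en \cite{Toe}. By Remark~\ref{modules} and Theorem~\ref{dualdescent}, compact generation of dualizable categories descends along pure maps of commutative ring spectra.

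\begin{question}
Is a dualizable $R$-linear category compactly generated as soon as it becomes so over a faithfully flat $R$-algebra?
\end{question}

\end{document}
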